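\documentclass[a4paper,12pt,reqno]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[left=2.5cm,right=2.5cm,bottom=3cm,top=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\dd}{\sqrt{-1}\partial\bar\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}

\begin{document}

\title[Singularity type and blow-up rate]{Singularity type and curvature blow-up rate of long time K\"ahler-Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the K\"ahler-Ricci flow on a compact K\"ahler manifold is of type III exactly when a finite \'etale cover of the manifold is a smooth torus fibration over a canonically polarized manifold. Neither projectivity nor abundance is assumed. On every other manifold with semi-ample canonical line bundle the curvature grows at least like $e^t$. We also show that the growth rate, unlike the singularity type, can depend on the initial metric, which answers a question of Fong and Zhang.
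\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a connected $n$-dimensional compact K\"ahler manifold with nef canonical line bundle $K_X$. For every K\"ahler metric $\omega_0$ the K\"ahler-Ricci flow
\begin{equation}\label{krf}
\partial_t\omega=-Ric(\omega)-\omega,\qquad\omega(0)=\omega_0,
\end{equation}
exists for all $t\ge0$. Put
$$Q(t)=\sup_X|Rm(\omega(t))|_{\omega(t)}.$$
In Hamilton's terminology, the solution is of type III if $Q$ is bounded, and of type IIb otherwise. This paper concerns the extent to which $X$ determines the behavior of $Q$.

When $K_X$ is semi-ample, Tosatti and Y.G. Zhang \cite{TZ} found the singularity type in most cases. They left open the case in which $n\ge3$ and the semi-ample fibration has singular fibers, while its general fiber is a finite quotient of a torus. Y.S. Zhang then proved the following, without a classification.

\begin{thm}\cite[Theorem 1.4]{Z1}\label{old}
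If $K_X$ is semi-ample, all solutions of \eqref{krf} on $X$ have the same singularity type.
\end{thm}

Wondo and Z. Zhang \cite{WZ} extended this to nef $K_X$. Recently Y.S. Zhang \cite{Z2} characterized the manifolds with a type III solution in three cases: projective manifolds with semi-ample $K_X$, K\"ahler manifolds of numerical dimension one, and K\"ahler threefolds. The projective case rests on a structure theorem of H\"oring \cite{Ho}, whose K\"ahler analog is left open in \cite{Z2}. Our first result covers all compact K\"ahler manifolds, and needs a curvature bound only along a sequence of times.

\begin{thm}\label{main}
For a compact K\"ahler manifold $X$ with nef $K_X$, the following are equivalent.
\begin{itemize}
\item[(1)] Some solution of \eqref{krf} satisfies $\liminf_{t\to\infty}Q(t)<\infty$.
\item[(2)] Every solution of \eqref{krf} is of type \textrm{III}.
\item[(3)] There are a finite \'etale cover $Z\to X$ and a holomorphic submersion $h:Z\to B$ onto a projective manifold with ample $K_B$, all of whose fibers are complex tori.
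\end{itemize}
In particular, (1) implies that $K_X$ is semi-ample.
\end{thm}

The base or the fibers in (3) may be points. For semi-ample $K_X$ there is an exponential gap between the two types.

\begin{thm}\label{gap}
If $K_X$ is semi-ample and $X$ does not satisfy (3), then every solution of \eqref{krf} satisfies $Q(t)\ge ce^t$ for some $c>0$ and all $t\ge0$.
\end{thm}

A non-flat Ricci-flat metric shows that the rate $e^t$ is optimal. In view of these results, one would like to strengthen Theorem \ref{old} from the type to the rate.

\begin{ques}\cite[Question 1.2 (2.1)]{FZ}
For a type \textrm{IIb} solution, does the blow-up rate of the curvature near a fiber depend on the initial metric?
\end{ques}

Fong and Zhang \cite{FZ} showed that it does not near a regular fiber. We show that it can near a singular fiber, and also globally.

\begin{thm}\label{rate}
There are a smooth projective threefold $X$, with $K_X$ semi-ample and $kod(X)=1$, and K\"ahler classes $\beta_1,\beta_2$ on $X$ such that
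\begin{itemize}
\item[(1)] every solution with $[\omega_0]=\beta_1$ satisfies $C^{-1}e^t\le Q(t)\le Ce^t$ for some $C$;
\item[(2)] every solution with $[\omega_0]=\beta_2$ satisfies $e^{-t}Q(t)\to\infty$.
\end{itemize}
The same holds if the supremum defining $Q$ is taken over any neighborhood of a singular fiber of the semi-ample fibration.
\end{thm}

Thus one solution of the unnormalized flow on $X$ has bounded curvature, while another has curvature tending to infinity.

Abundance for projective varieties has recently been announced in \cite{OA1}; see \cite{HL} for related work on K\"ahler pairs. We use neither. We do not prove Theorem \ref{gap} for nef $K_X$ independently of abundance, and we do not determine the exact rate in Theorem \ref{rate}(2).

Section \ref{prelim} contains estimates for the K\"ahler potentials. In Section \ref{secgap} we prove Theorem \ref{gap}, by means of a structure theorem for K\"ahler torus fibrations. In Section \ref{secmain} we prove Theorem \ref{main}, using collapsing theory to produce the fibration. Section \ref{ex} gives the example for Theorem \ref{rate}.

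\section{Estimates along the K\"ahler-Ricci flow}\label{prelim}
Write $K=2\pi c_1(K_X)$, let $m$ be the largest integer with $K^m\ne0$, and put $k=n-m$. The solution starting from $\lambda\omega_0$ equals $\frac{\lambda+\tau}{1+\tau}\omega(\log(1+\tau/\lambda))$ at time $\log(1+\tau)$. So there is no loss in assuming that $[\omega_0]-K$ contains a K\"ahler form $\beta$. Choose a smooth form $\chi\in K$ and a volume form $\Omega$ with $\dd\log\Omega=\chi$. Then \eqref{krf} becomes
$$\omega(t)=\theta_t+\dd\varphi,\qquad\theta_t=\chi+e^{-t}\beta,\qquad\mu_t:=e^{kt}\omega(t)^n=e^{\varphi+\dot\varphi}\Omega.$$
The mass of $\mu_t$ has a positive limit. Another choice of $\chi$ changes $\varphi$ by a fixed smooth function. Let $P$ be the largest nonpositive $\chi$-plurisubharmonic ($\chi$-psh) function.

\begin{lem}\label{known}
There is a constant $C$ such that, for all $t\ge0$,
$$P-C\le\varphi\le C,\qquad\dot\varphi\le C,\qquad\ddot\varphi+\dot\varphi\le C,\qquad\operatorname{diam}(X,\omega(t))\le C.$$
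\end{lem}

For the first two estimates see \cite{FGS} and \cite[proof of Theorem 8.1]{To}. The third is the lower bound for the scalar curvature. The last follows from $\mu_t\le C\Omega$ by \cite{GT,GPSS}. They all hold for nef $K_X$.

The next lemma is known for semi-ample $K_X$ by the work of Song and Tian \cite{ST12,ST16}. We need it before a fibration is available.

\begin{lem}\label{static}
If $\chi\ge0$, then $\varphi$ and $\dot\varphi$ are uniformly bounded, and $\dot\varphi\to0$ in $L^1(\Omega)$.
\end{lem}

\begin{proof}
Here $P=0$, so $\varphi$ is bounded. Integrating $\dot\varphi(t+s)-C\le e^{-s}(\dot\varphi(t)-C)$ over $0\le s\le1$ bounds $\dot\varphi$ from below. Hence $\ddot\varphi\le C$ and $C^{-1}\Omega\le\mu_t\le C\Omega$.

Fix $s\in\R$ and $p\ge2$, and put $w=\varphi(t+s)-\varphi(t)$. We claim that
\begin{equation}\label{comp}
\limsup_{t\to\infty}\int_Xw_+^{p-1}(\mu_{t+s}-\mu_t)\le0.
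\end{equation}
Along a sequence of times, we may assume that $\varphi(t),\varphi(t+s)$ converge in $L^1$ to bounded $\chi$-psh functions $\psi_0,\psi_1$, and that $\mu_t,\mu_{t+s}$ converge weak-$*$ in $L^\infty$ to $\nu_0,\nu_1$. Put $\psi=(\psi_0+\psi_1)/2$. Since $K^{m+1}=0$, we have in total variation
$$e^{kt}(\theta_t+\dd\psi)^n\to M:=\binom nm(\chi+\dd\psi)^m\wedge\beta^k.$$
The potentials are uniformly bounded and $M$ does not charge pluripolar sets, so they also converge in $L^1(M)$ (see \cite[Lemma 5.2]{Ce} and its proof). Apply the comparison principle on $\{\psi+a<\varphi(t+s)\}$ and on $\{\varphi(t)+a<\psi\}$. For all but countably many $a$ we may pass to the limit, and get
$$\nu_1\{\psi_1-\psi_0>2a\}\le M\{\psi_1-\psi_0>2a\}\le\nu_0\{\psi_1-\psi_0>2a\}.$$
Integration against $a^{p-2}da$ over $a>0$ proves \eqref{comp}.

Now $\mu_{t+s}\ge(1+w+\dot w)\mu_t$ and $\partial_t\mu_t\le C\mu_t$. So \eqref{comp} shows that $I=\int_Xw_+^p\mu_t$ satisfies $I'\le-(p-C)I+o(1)$. Taking $p>C$ gives $I\to0$. Using both signs of $s$, we find $w\to0$ in $L^1$. Finally, for $s>0$,
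$$\frac{\varphi(t+s)-\varphi(t)}s-Cs\le\dot\varphi(t)\le\frac{\varphi(t)-\varphi(t-s)}s+Cs.$$
Let $t\to\infty$ and then $s\to0$.
\end{proof}

\section{Proof of Theorem \ref{gap}}\label{secgap}
The main step does not involve the flow.

\begin{thm}\label{structure}
Let $f:X\to Y$ be a surjective holomorphic map with connected fibers from a compact K\"ahler manifold to a normal complex space. Suppose that the general fiber is a finite \'etale quotient of a $k$-dimensional torus, and that no fiber contains a rational curve. Then a finite \'etale cover $Z$ of $X$ admits a holomorphic submersion $h:Z\to B$ onto a compact K\"ahler manifold, whose fibers are $k$-dimensional tori and are mapped into fibers of $f$. Moreover, every holomorphic map $\mathbb P^1\to B$ lifts to $Z$.
\end{thm}

For related results, mostly in the projective case, see \cite{Ko,Ho,BC}. The covering in Step 4 follows the pattern of \cite[Section 6]{Ko}. To treat the singular fibers we use bubbling arguments.

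\begin{proof}
We may assume $k>0$. Fix a K\"ahler form $\omega$ on $X$. Let $Y^\circ$ be the set of smooth points of $Y$ which are regular values, and $X^\circ=f^{-1}(Y^\circ)$. All fibers over $Y^\circ$ have vanishing real Chern classes, so they are torus quotients by Yau's theorem. For $x\in X^\circ$, let $\Lambda_x$ be the translation subgroup of the fundamental group of the fiber, based at $x$. Let
$$g_x:T_x=\Lambda_{x,\R}/\Lambda_x\to X,\qquad g_x(0)=x,$$
be the corresponding covering of the fiber. The $\Lambda_x$ form a local system $\Lambda$ on $X^\circ$. Let $h_x$ be the flat metric obtained by averaging $g_x^*\omega$ over translations. Its K\"ahler form is a locally constant symplectic form on $\Lambda_\R$. Thus the $T_x$ have constant volume, and they define local holomorphic period maps to the Siegel domain, which we realize as a bounded convex domain.

We will use that a holomorphic map of finite area from $\C$ or $\C^*$ to $X$ extends to $\mathbb P^1$. Such a map is therefore constant if it takes values in a fiber.

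\emph{Step 1. The tori $(T_x,h_x)$ form a precompact family.}
Let $\lambda\in\Lambda_x$ be a shortest nonzero vector and $\varepsilon$ its length. By Mahler's criterion, it suffices to exclude that $\varepsilon\to0$ along a sequence.

Choose a closed real $2$-form $\omega'$ with rational class and $|\omega'-\omega|_\omega\le1/2$ in operator norm. By the Cauchy-Schwarz inequality, the average of $g_x^*\omega'$ defines a $2$-bi-Lipschitz map $\Lambda_{x,\R}\to\Lambda_{x,\R}^*$. This map is rational and locally constant in $x$. Hence nonzero vectors of the dual lattice have length at least $\varepsilon/C$, and the transference inequality for lattices gives $\operatorname{diam}T_x\le C/\varepsilon$.

Write $g_x^*\omega=h_x+\dd\psi$ with $\max\psi=0$. Lift $\psi$ to Euclidean $\C^k$, with the origin at a maximum point. The functions $\varepsilon^2\psi(z/\varepsilon)$ are nonpositive, vanish at $0$, and have complex Hessians bounded below. So they are bounded in $L^2_{loc}$. By the diameter bound, the mean of $\psi^2$ over $T_x$ is at most $CL^2$, where $L=\varepsilon^{-2}$.

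For $a\in T_x$ consider the cylinder $u_a(z)=g_x(a+z\lambda)$, $z\in\C/\mathbb Z$. Let $A_j(a)$ be its area over $\{|\operatorname{Im}z|\le jL\}$. The mean of $A_1$ over $T_x$ is the flat area, a constant $a_0>0$ independent of $x$. Integrating by parts against a cutoff function of $\operatorname{Im}z/L$ gives
$$A_2(a)\le C+CL^{-2}\int_{|\operatorname{Im}z|\le3L}|\psi(a+z\lambda)|.$$
So the mean of $A_2^2$ is bounded. Since $A_1\le A_2$, we can choose $a$ with $A_2(a)\le C'$ and $A_1(a)\ge a_0/2$, for a uniform $C'$.

For these cylinders, $|du_a|\to0$ uniformly on $\{|\operatorname{Im}z|\le L\}$. Otherwise translation, and rescaling if the derivatives are unbounded, would give a nonconstant map of finite area from $\C^*$ or $\C$ to a fiber. Thus all circles of the cylinder are short, and they bound a smooth family of small discs. By Stokes' theorem $A_1(a)$ is the difference of the integrals of $\omega$ over the two end discs. So $A_1(a)\to0$, a contradiction.

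\emph{Step 2. The derivatives $dg_x$ are uniformly bounded.}
Otherwise, rescaling at a maximum of $|dg_x|$ gives a nonconstant holomorphic map $u$ from $\C^k$ to a fiber. On the universal cover of $T_x$, the quantity $r^{2-2k}\int_{B_r}g_x^*\omega\wedge h_x^{k-1}$ increases with $r$, and it is bounded at $r=1$ by Step 1. So the same quantity for $u$ is bounded for all $r$. Up to a constant, it is the average area of $u|_{\ell\cap B_r}$ over the lines $\ell$ through $0$. Hence $u$ is constant on almost every such line, a contradiction.

Consequently every sequence $g_{x_j}$ subconverges smoothly to a holomorphic map $g:T\to X$ from a torus. The class $g^*[\omega]$ is K\"ahler, so $g$ has finite fibers. This proves:
\begin{itemize}
\item[$(*)$] If $C^{-1}\le|\lambda_j|_{h_{x_j}}\le C$, the paths $s\mapsto g_{x_j}(s\lambda_j)$, $|s|\le1$, cannot converge to a constant path.
\end{itemize}

\emph{Step 3. Extension over $X$.}
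A local flat section $\lambda$ of $\Lambda_\R$ defines a holomorphic vector field $\xi_\lambda(x)=(dg_x)_0(\lambda)$ on $X^\circ$. Its flow lines are $s\mapsto g_x(s\lambda)$, and $|\xi_\lambda|\le C|\lambda|_{h_x}$.

Near a general point of a divisorial component of $X\setminus X^\circ$, choose coordinates $(z,z')$ in which this set is $\{z=0\}$ and a power of $z$ is the pullback of a local function on $Y$. Let $\gamma$ be the monodromy of $\Lambda$ around $z=0$. The Poincar\'e length of the circle $|z|=r$ in the punctured disc tends to zero with $r$. By the Schwarz lemma for the period map, $\gamma$ distorts $h_x$ by a factor tending to $1$. By Step 1, $\gamma$ is then conjugate to an isometry of a limiting lattice, so it has a finite order $l$.

Pass to the cover $z=\zeta^l$. The period map is single-valued and bounded there, so it extends over $\zeta=0$. By convexity and the maximum principle, the extension takes values in the open Siegel domain. Thus $|\lambda|_{h_x}$ is locally bounded above and below for each flat $\lambda\ne0$. Since $\xi_\lambda$ is tangent to the fibers of $f$, it has the form $\sum a_i(\zeta,z')\partial/\partial z_i'$. The $a_i$ are bounded, so they extend holomorphically. Monodromy acts on them by rotating $\zeta$, so $\xi_{\gamma\lambda-\lambda}$ vanishes on $\{\zeta=0\}$. By $(*)$, $\gamma\lambda=\lambda$.

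It follows that $\Lambda$ extends to a local system on $X$. By the same boundedness arguments, the period maps, the metrics $h_x$ and the commuting fields $\xi_\lambda$ extend over $X$. By $(*)$, $\xi_\lambda$ has no zeros if $\lambda\ne0$. So these fields span a regular holomorphic foliation of rank $k$, with leaves contained in fibers of $f$. By continuity $h_x$ is parallel along the leaves. The flows are therefore complete, and define $g_x$ on $\Lambda_{x,\R}$ for all $x\in X$. Again by continuity, $g_x$ descends to $T_x$ and $g_x^*\Lambda$ is trivial. Thus $g_x$ is a finite covering of the leaf through $x$.

\emph{Step 4. The \'etale cover.}
The monodromy of $\Lambda$ along a leaf preserves $h_x$, so it is finite. Replace $X$ by the finite \'etale cover defined by the monodromy of $\Lambda/3\Lambda$; the maps $g_x$ lift to it. By Minkowski's lemma, $\Lambda$ is now trivial along each leaf. Each leaf then has a saturated neighborhood on which the real torus $\Lambda_\R/\Lambda$ acts by biholomorphisms, with finite stabilizers and with the leaves as orbits.

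Averaging $\omega$ over these local actions gives an invariant K\"ahler form $\bar\omega$ on $X$. Let $\vartheta:TX\to\Lambda_\R$ be the $\bar\omega$-orthogonal projection onto the leaves. The forms $\iota_{\xi_\lambda}\bar\omega$ are closed, and the pairing $\bar\omega(\xi_\lambda,\xi_{\lambda'})$ is constant and nondegenerate. So $d\vartheta=0$. The map
$$g_x^*:H^1(X,\Lambda_\R)\to\operatorname{End}(\Lambda_x)\otimes\R$$
is defined over $\mathbb Q$ and sends $[\vartheta]$ to the identity. Hence there are $c\in H^1(X,\Lambda)$ and $N\ge1$ with $g_x^*c=N\cdot\mathrm{id}$ for one, and so for every, $x$.

The reduction of $c$ modulo $N$ defines a $\Lambda/N\Lambda$-torsor over $X$. Let $Z$ be a connected component of it. A leaf in $X$ has the form $\Lambda_\R/\Lambda'$, where $\Lambda'$ contains $\Lambda$ with finite index. On it $c$ is the homomorphism $\Lambda'\to\Lambda$, $\lambda\mapsto N\lambda$, whose reduction modulo $N$ has kernel $\Lambda$. So the local torus actions lift to free actions on $Z$. The leaf space $B$ of $Z$ is therefore a complex manifold, and $h:Z\to B$ is a torus submersion. The fiber integral $h_*(\bar\omega^{k+1})$ is a K\"ahler form on $B$. Finally, $\ker\vartheta$ is a flat connection for $h$ with complex horizontal spaces, so maps from $\mathbb P^1$ lift holomorphically.
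\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
Let $f:X\to X_{can}$ be the semi-ample fibration. A rational curve in a fiber has $\omega(t)$-area $Ce^{-t}$. If there is one, the Gauss-Bonnet formula gives $Q(t)\ge ce^t$, as in \cite[Proposition 1.4]{TZ}. If a smooth fiber $X_y$ is not a torus quotient, then $k\ge2$ and $c_2(X_y)\cdot[\omega_0]^{k-2}>0$ by Yau's theorem. The normal bundle of $X_y$ is trivial, so Chern-Weil theory gives
\begin{equation}\label{c2}
ce^{-(k-2)t}=\int_{X_y}c_2(X,\omega(t))\wedge\omega(t)^{k-2}\le Ce^{-kt}\sup_{X_y}|Rm(\omega(t))|^2.
\end{equation}
Again $Q(t)\ge c'e^t$.

In the remaining case Theorem \ref{structure} applies, and we must show that $K_B$ is ample. We have $K_Z=h^*(K_B+L)$ with $L=h_*K_{Z/B}$. The curvature $\omega_{WP}$ of the Hodge metric on $L$ is the pullback, by the period map, of an invariant K\"ahler metric on the Siegel domain. A multiple of $K_B+L$ is the pullback of an ample bundle under the generically finite map $B\to X_{can}$. Hence $K_B+L$ is nef and big, and the K\"ahler manifold $B$ is projective.

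On a rational curve in $B$ the period map is constant, so $L$ has degree zero. The curve lifts to $Z$, and the lift is not contracted in $X_{can}$. So $K_B$ has positive degree on every rational curve, and $K_B$ is nef by the cone theorem.

As in \cite{WY}, fix a K\"ahler form $\omega_B$ and solve $Ric(\omega_\varepsilon)=-\omega_\varepsilon+\varepsilon\omega_B$. The Siegel domain has negative holomorphic sectional curvature, so the Schwarz lemma \cite{Roy} gives $\omega_{WP}\le C\omega_\varepsilon$, uniformly in $\varepsilon$. Letting $\varepsilon\to0$ shows that $CK_B-L$ is nef. Therefore $(C+1)K_B=(K_B+L)+(CK_B-L)$ is big. A nef and big canonical bundle which is not ample has degree zero on some rational curve \cite{Ka}. So $K_B$ is ample, and (3) holds.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{secmain}
If (3) holds, then $K_B+L$ is ample, because $L$ is semi-positive. So $h$ is the semi-ample fibration of $Z$, and (2) follows from \cite[Theorem 1.5]{TZ} applied on $Z$. Clearly (2) implies (1). By Theorem \ref{gap}, it remains to prove the following.

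\begin{thm}\label{abund}
If $K_X$ is nef and $Q(t_i)$ is bounded along a sequence $t_i\to\infty$, then $K_X$ is semi-ample.
\end{thm}

The idea is to pass to a limit on local covers, and to show by a Bochner formula that $X$ collapses only in the directions in which $K_X$ is flat.

\begin{proof}
The cases $m=0$ and $m=n$ are classical, so assume $0<m<n$. Replace $t_i$ by $t_i+\delta$ for a small $\delta>0$. By the doubling time estimate and Shi's estimates, all derivatives of the curvature of $\omega_i=\omega(t_i)$ are then bounded. Put $\varphi_i=\varphi(t_i)$ and $v_i=\operatorname{Vol}(X,\omega_i)$. We pass to subsequences freely.

\emph{Step 1. Local covers.}
Fix $r>0$ small in terms of the curvature bound. By the diameter bound, $(X,\omega_i)$ has an $r$-dense subset of fixed cardinality. The exponential maps at its points give a local diffeomorphism $\pi_i:U(10r)\to X$, where $U(s)$ denotes a fixed finite disjoint union of Euclidean balls of radius $s$. The pulled back K\"ahler structures converge smoothly to a K\"ahler structure $(g,J,\omega_g)$. Put $U=U(9r)$. For all $x\in X$,
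\begin{equation}\label{count}
\#(\pi_i^{-1}(x)\cap U)\le C/v_i,\qquad\#(\pi_i^{-1}(x)\cap U(3r))\ge1/(Cv_i).
\end{equation}
Indeed, let $N(x,s)$ count the preimages of $x$ in one of the balls, within radius $s$. Path lifting gives $N(x,s)\le N(x',s+d(x,x'))$. For the first bound, integrate over $x'\in B(x,r)$, which has volume at least $v_i/C$ by volume comparison. For the second, choose a center within distance $r$ of $x$ and integrate $N(x',r)\le N(x,3r)$ over $x'\in X$.

Since $\mu_t\le C\Omega$, \eqref{count} gives for every function $u$ on $X$
\begin{equation}\label{transfer}
\|\pi_i^*u\|_{L^1(U)}\le C\|u\|_{L^1(X,\Omega)}.
\end{equation}

We use the following description of the Gromov-Hausdorff limit $Y$ of $(X,\omega_i)$; see \cite[Sections 3, 4]{Fu} and \cite[Section 5]{Lo}. The local deck transformations of $\pi_i$ converge to a closed pseudogroup $\mathcal G$ of local isometries of $(U,g)$, here holomorphic. The $\pi_i$ converge to the quotient map $\pi:U\to U/\mathcal G=Y$. The elements of $\mathcal G$ near the identity are the flows of a locally constant, $\mathcal G$-invariant sheaf $\mathfrak g$ of nilpotent Lie algebras of Killing fields. Locally, $Y$ is the quotient of a slice transverse to an orbit by the compact isotropy group. In particular $Y$ is an orbifold if the nonzero elements of $\mathfrak g$ have no zeros.

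\emph{Step 2. The bound $\omega_i\le C\beta$.}
We first show that $P$ has zero Lelong numbers. (For projective $X$ this is announced in \cite{OA2}, with no curvature assumption.) The $\varphi_i$ converge in $L^1$ to a $\chi$-psh function, which is at most $P+C_0$ for some $C_0$. The functions $w_i=P+C_0-\varphi_i$ are $\omega_i$-psh, and they are bounded above by Lemma \ref{known}. Their negative parts tend to zero in $L^1(\Omega)$, and hence in $L^1(U)$ by \eqref{transfer}. Suppose that $P$ has Lelong number $c>0$ at $x$. Take holomorphic coordinates $z$ of uniform size for $\pi_i^*\omega_i$, centered at a lift of $x$ in $U(2r)$. Then $\pi_i^*w_i\le c\log|z|+C$ uniformly in $i$, a contradiction.

The Chern-Lu inequality and the curvature bound give
$$\Delta_\beta\log tr_\beta\omega_i\ge-C-Ctr_\beta\omega_i,\qquad\Delta_\beta\varphi_i=tr_\beta\omega_i+O(1).$$
The maximum principle for $\log tr_\beta\omega_i+A\varphi_i$, with $A$ large, yields $tr_\beta\omega_i\le Ce^{-A\varphi_i}\le C'e^{-AP}$. By Skoda's theorem $e^{-AP}\in L^p$ for every finite $p$. So $\varphi_i$ is bounded in $W^{2,p}$, and hence in $L^\infty$. This proves $\omega_i\le C\beta$.

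We can now cover $X$ by fixed small balls $W$ on which $\pi_i$ has holomorphic, uniformly Lipschitz sections $\Phi_i:W\to U(2r)$. They converge smoothly to holomorphic maps $\Phi:W\to U$. So $\omega_i$ converges smoothly to a semi-positive form $T\in K$, with $T|_W=\Phi^*\omega_g$.

From now on take $\chi=T$. Then $\varphi_i$ converges to a constant. By Lemma \ref{static}, so does $u_i=(\varphi+\dot\varphi)(t_i)$ in $L^1(\Omega)$. Pass to the weak limit in $-Ric(\omega_i)=T+\dd u_i$, first on $U$ using \eqref{transfer} and $T\ge0$, and then on $W$. We obtain
\begin{equation}\label{ric}
Ric(\omega_g)\le0,\qquad-\Phi^*Ric(\omega_g)=T=\Phi^*\omega_g.
\end{equation}

\emph{Step 3. A divergence formula.}
Choose $0\le a\in C_c^\infty(U(4r))$ with $a=1$ on $U(3r)$, and put
$$c_i(y)=a(y)\Big/\Big(v_i\sum_{\pi_i(y')=\pi_i(y)}a(y')\Big).$$
By \eqref{count}, the $c_i$ are bounded in $C^2$ and converge in $C^1$ to a function $c\ge0$ which is positive on $U(3r)$. We claim that
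\begin{equation}\label{div}
\int_U\langle\nabla c,\eta\rangle\,dV_g=0
\end{equation}
for every continuous $\mathcal G$-invariant vector field $\eta$. Write the corresponding integral for $c_i$ as an integral over $X$ of a sum over the fiber of $\pi_i$. The vectors $d\pi_i(\nabla c_i)$ are bounded and have sum zero, since the sum of the $c_i$ is constant. By invariance, the vectors $d\pi_i(\eta)$ in this sum differ from each other by $o(1)$, uniformly. So the integral is at most $v_i\cdot Cv_i^{-1}\cdot o(1)$ in absolute value.

\emph{Step 4. The Bochner argument.}
We adapt an argument of Rong \cite{Ro}. Suppose $\mathfrak g\ne0$. On each ball of $U$ take a basis $\xi_1,\dots,\xi_l$ of the center $\mathfrak z$ of $\mathfrak g$, and put $\rho=\log|\xi_1\wedge\dots\wedge\xi_l|$. An effective abelian isometric action is generically locally free, and the $\xi_a$ are real analytic in holomorphic coordinates. So $S=\{\rho=-\infty\}$ is a closed invariant null set. A change of basis adds a constant to $\rho$, so $\nabla\rho$ is $\mathcal G$-invariant off $S$.

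At a point outside $S$ choose the basis orthonormal, and let $H$ be its orthogonal complement. For $G_{ab}=\langle\xi_a,\xi_b\rangle$ and the Riemannian Laplacian we have
$$\nabla G_{ab}=-2\nabla_{\xi_a}\xi_b\in H,\qquad\Delta G_{ab}=2\langle\nabla\xi_a,\nabla\xi_b\rangle-2Ric(\xi_a,\xi_b).$$
Since $\rho=\frac12\log\det G$, this gives
\begin{equation}\label{boch}
\Delta\rho=\sum_a\big|(\nabla\xi_a)|_{H\times H}\big|^2-\sum_aRic(\xi_a,\xi_a)\ge0.
\end{equation}
So $\rho$ is subharmonic, also across $S$, and $\nabla\rho\in L^1_{loc}$. Apply \eqref{div} to $\nabla\rho$ multiplied by continuous functions on $Y$ which vanish near $\pi(S)$ and increase to $1$ off $\pi(S)$. In the limit, the positive measure $\Delta\rho$ integrates $c$ to zero. Hence $\rho$ is harmonic on $U(3r)$, which meets every orbit. Thus $S$ is empty and both sums in \eqref{boch} vanish. This means that $H$ is integrable and that $Ric(\xi,\cdot)=0$ for $\xi\in\mathfrak z$.

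The orthogonal projection $\vartheta:TU\to\mathfrak z$ is now a closed $\mathfrak g$-invariant $1$-form. For $\xi,\xi'\in\mathfrak g$ this gives $\vartheta([\xi,\xi'])=d\vartheta(\xi,\xi')=0$. So $[\mathfrak g,\mathfrak g]\cap\mathfrak z=0$, and $\mathfrak g=\mathfrak z$ by nilpotency. We conclude that $Y$ is an orbifold, and that $-Ric(\omega_g)$ descends to a closed orbifold $2$-form $\sigma$ on $Y$. These conclusions are trivial if $\mathfrak g=0$.

\emph{Step 5. The fibration.}
The identity maps $(X,\beta)\to(X,\omega_i)$ converge to a surjection $F:X\to Y$, locally equal to $\pi\circ\Phi$. Its fibers are connected, because each neighborhood of a fiber contains an $\omega_i$-ball which contains the fiber.

By \eqref{ric}, $T=F^*\sigma$. In orbifold charts we therefore have $\ker dF\subset\ker T=\ker d\Phi\subset\ker dF$. The maximal real rank of $T$ is $2m$, so $\dim_\R Y=2m$ by Sard's theorem. Over a regular value of $F$ the form $\sigma$ is nondegenerate. There the tangent space to the orbit is the kernel of $Ric(\omega_g)$, so it is $J$-invariant. By density this holds everywhere. The leaves of $H$ are thus complex submanifolds. They give $Y$ the structure of a K\"ahler orbifold $(Y,\omega_Y)$ for which $F$ is holomorphic. Moreover $F^*\sigma=\Phi^*\omega_g\ge F^*\omega_Y$. Hence $\sigma\ge\omega_Y$ at regular values, and so everywhere.

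Let $V=\mathbb B/\Gamma$ be a small orbifold chart. Since $\sigma$ has a potential on $V$, the bundle $K_X$ is unitary flat on $F^{-1}(V)$. We claim that its holonomy character $\kappa$ has finite order. Remove from $V$ a hypersurface containing the branch locus and the critical values of $F$. Call the result $V^\circ$, and its preimage in the ball $\mathbb B^\circ$. The smooth fibers have $c_1=0$, hence torsion canonical bundle, so a power of $\kappa$ descends to $\pi_1(V^\circ)$. The finite index subgroup $\pi_1(\mathbb B^\circ)$ is normally generated by finitely many meridians. Since $F$ is surjective and lifts locally to $\mathbb B$, a positive power of each meridian is freely homotopic to the image of the boundary of a small holomorphic disc in $X$. The character $\kappa$ is trivial on such a boundary. As $\pi_1(F^{-1}(V^\circ))$ surjects onto $\pi_1(F^{-1}(V))$, the claim follows.

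So a multiple of $K_X$ is trivial locally over $Y$, and equals $F^*A$ for a line bundle $A$ on $Y$. The curvature of $A$ is a positive multiple of $\sigma$. By the orbifold Kodaira theorem \cite{Ba}, $A$ is ample. Theorems \ref{abund} and \ref{main} are proved.
\end{proof}

\section{An example}\label{ex}
We now prove Theorem \ref{rate}. The threefold is fibered by Kummer surfaces. The class $\beta_2$ is orthogonal to a $(-2)$-class whose period tends to zero at a singular fiber, and $\beta_1$ is not.

\subsection{The threefold and the two classes}
Let $\mathcal A_2(N)$ be the moduli space of principally polarized abelian surfaces with level $N$ structure. The finite group $G=\Gamma(2)/\pm\Gamma(4)$ acts on $\mathcal A_2(4)$ and on the universal family of smooth Kummer surfaces over it. An automorphism $\gamma\ne\pm1$ of a principally polarized abelian surface which fixes the $2$-torsion is an involution, and $(1\pm\gamma)/2$ split the surface as a polarized product $E_1\times E_2$. So the stabilizers in $G$ are trivial off the product locus. On that locus they are generated by $\iota=(-1,1)$, which changes the sign of the off-diagonal period $z_{12}$. The locus itself is locally $\{z_{12}=0\}$.

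The Satake boundary of $\mathcal A_2(2)=\mathcal A_2(4)/G$ has codimension two. A general complete intersection curve of high degree therefore avoids it, and meets the product locus transversally in a nonempty set. Its preimage $B\subset\mathcal A_2(4)$ is a smooth connected compact curve of genus at least two. Let $p:\mathcal X\to B$ be the Kummer family. We call the points of $B$ on the product locus \emph{special}. At such a point $z_{12}$ is a coordinate on $B$.

On a special fiber $S=\operatorname{Km}(E_1\times E_2)$, the involution $\iota$ fixes exactly eight disjoint smooth rational curves $\Sigma_1,\dots,\Sigma_8$. The first four come from the curves $\{e\}\times E_2$ and the others from $E_1\times\{e\}$, where $2e=0$. It acts by $-1$ on their normal bundles in $\mathcal X$. Blow up all these curves in all special fibers, call the exceptional divisor $E$, and let $X$ be the quotient by $G$. Then $X$ is a smooth projective crepant resolution of $\mathcal X/G$. The bundle $K_{\mathcal X}$ is the pullback of the ample bundle $K_B+p_*K_{\mathcal X/B}$. So $K_X$ is semi-ample, with fibration $X\to B/G$, and the singular fibers lie over the images of the special points.

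A $G$-linearized $\mathbb Q$-line bundle on the blow-up descends to $X$, and ampleness is preserved. Fix a $G$-linearized ample bundle $\mathcal L$ on $\mathcal X$ and a sufficiently small rational $s>0$, and put
$$L_1=\mathcal L-sE,\qquad\beta_1=2\pi c_1(L_1).$$

To define $\beta_2$, let $N_1,\dots,N_{16}$ be the exceptional curves of a Kummer fiber, and let $H$ be the class with $H^2=4$ induced by twice the polarization. The class
$$D=H-\tfrac14\textstyle\sum_iN_i$$
is the restriction of a $G$-linearized $\mathbb Q$-line bundle on $\mathcal X$, also denoted $D$. A non-special fiber is the Kummer surface of a Jacobian, and $2D$ embeds it as an intersection of three quadrics in $\mathbb P^5$ \cite[Section 10.3]{Do}. On a special fiber $H=F_1+F_2$, where $F_1,F_2$ are the fiber classes of the two elliptic fibrations. For $j\le4$, $F_1$ is the sum of $2\Sigma_j$ and four of the $N_i$, and likewise for $F_2$ and $j\ge5$. Hence
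$$2D=2F_2+\Sigma_1+\dots+\Sigma_4=2F_1+\Sigma_5+\dots+\Sigma_8.$$
Together with $D^2=2$ and $D\cdot N_i=1/2$, this shows that $D|_S$ is nef and big and has degree zero exactly on the $\Sigma_j$. By the relative base point free theorem, for a sufficiently ample $G$-linearized bundle $A$ on $B$, a multiple of $D+p^*A$ defines a morphism contracting exactly these curves.

Transport the class of $\Sigma_j$ to nearby fibers. By the formula for $F_1$ or $F_2$, the period of the holomorphic $2$-form on it is a nonzero multiple of $z_{12}$, so it has a simple zero. The class of the extension
$$0\to\mathcal O(-2)\to N_{\Sigma_j/\mathcal X}\to\mathcal O\to0$$
is the first order obstruction to deforming $\Sigma_j$, which is the derivative of this period. Thus $N_{\Sigma_j/\mathcal X}=\mathcal O(-1)^{\oplus2}$, and $-E|_E$ is ample. It follows that $L_2=D+p^*A-s'E$ is ample for small rational $s'>0$. Put $\beta_2=2\pi c_1(L_2)$.

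\begin{proof}[Proof of Theorem \ref{rate}(2)]
Let $S_b$ be a non-special fiber close to a special one. Let $\omega_b$ be its Ricci-flat metric in the class $2\pi D$, and $\Omega_b$ a holomorphic $2$-form with $\Omega_b\wedge\bar\Omega_b=2\omega_b^2$. The transported class $\delta$ of $\Sigma_1$ satisfies $\delta^2=-2$ and $\delta\cdot\omega_b=0$. After a change of phase, $\delta\cdot\Omega_b=\varepsilon_b>0$, and $\varepsilon_b\to0$ as $b$ tends to the special point.

Perform the hyperk\"ahler rotation which makes $\operatorname{Re}\Omega_b$ the K\"ahler form. Then $\delta$ has type $(1,1)$, and it is effective by Riemann-Roch. One of its components is a $(-2)$-curve of area at most $\varepsilon_b$. By Gauss-Bonnet, $\sup|Rm(\omega_b)|\ge c/\varepsilon_b$.

Return to the original complex structure. At each point the holomorphic sectional curvature of $\omega_b$ has mean zero and determines $Rm$. So its maximum on $S_b$ is at least $c'/\varepsilon_b$. By \cite[Theorem 1.1]{TZ}, $e^t\omega(t)|_{S_b}\to\omega_b$ smoothly. Holomorphic sectional curvature decreases on passing to a submanifold, so
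$$\liminf_{t\to\infty}e^{-t}\sup_{S_b}|Rm(\omega(t))|\ge c''/\varepsilon_b,$$
with $c''$ independent of $b$. Let $b$ tend to the special point.
\end{proof}

\subsection{An approximate solution}
For $\beta_1$ we use the unnormalized flow $\tilde\omega(\tau)=e^t\omega(t)$, where $\tau=e^t-1$. It solves $\partial_\tau\tilde\omega=-Ric(\tilde\omega)$ in the classes $\beta_1+\tau K$. We glue a complete Ricci-flat model into a semi-Ricci-flat metric, as is done for the elliptic equation in \cite{GW,Li}.

We write Hermitian metrics on line bundles additively, as weights $\phi$ with curvature $\dd\phi$. For a weight on a canonical bundle, $e^\phi$ is a volume form. Away from $E$, weights on $L_1$ are identified with invariant weights on $\mathcal L$. All choices below are made $G$-equivariantly. For positively curved weights $\phi(\tau)$ on $L_1+\tau K_X$, define the function
$$\mathcal E(\phi)=\log\frac{(\dd\phi)^3}{\tau e^{\partial_\tau\phi}}.$$
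Put $\varrho=1+\tau^{1/2}d_B$, where $d_B$ is the distance in $B$ to the set of special points.

\begin{lem}\label{approx}
For large $\tau$ there are smooth weights $\hat\phi(\tau)$ on $L_1+\tau K_X$ and smooth functions $\Psi(\tau)$ on $X$ with the following properties.
\begin{itemize}
\item[(a)] The forms $\hat\omega=\dd\hat\phi$ are K\"ahler, and $\hat\omega^3/\tau$ is uniformly equivalent to a fixed volume form. Every point is the center of a holomorphic coordinate ball of uniform size in which $\hat\omega$ is uniformly equivalent to the Euclidean metric, with uniform bounds on all derivatives. Also $|\partial_\tau\hat\omega|_{\hat\omega}\le C$.
\item[(b)] $|\mathcal E(\hat\phi)|\le C\tau^{-1/2}\varrho^{-3}$.
\item[(c)] $|\Psi|\le C\log\tau$, $|\partial_\tau\Psi|\le C/\tau$, and
$$|\dd\Psi|_{\hat\omega}\le C(\varrho^{-3}+\tau^{-1}),\qquad\Delta_{\hat\omega}\Psi\ge C^{-1}\varrho^{-3}-C\tau^{-1}.$$
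\end{itemize}
\end{lem}

\begin{proof}
Let $\phi_F$ be a smooth weight on $\mathcal L$ whose curvature $\omega_F$ is Ricci-flat on the fibers of $p$. Solving the twisted K\"ahler-Einstein equation of \cite{ST12} on the curve $B$ gives a smooth weight $\phi_B$ on $K_{\mathcal X}$, pulled back from $B$, such that $\omega_B=\dd\phi_B$ is K\"ahler on $B$ and
$$3\omega_B\wedge\omega_F^2=e^{\phi_B}.$$
Near a special point take a coordinate disc $\Delta$, with coordinate $w$ satisfying $\iota^*w=-w$. Since $\iota$ is anti-symplectic on $S$, there is an invariant generator $\Theta$ of $K_{\mathcal X}$ over $\Delta$. In this frame $\phi_B$ is an even function of $w$. Adjusting $\Theta$ and scaling $w$, we arrange that $\phi_B=|w|^2+O(|w|^4)$. We use this frame near each special fiber. Let $\kappa(|w|)$ be a cutoff function supported in $\Delta$ and equal to $1$ near $0$.

\emph{Step 1. The model.}
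Put $\eta=\tau^{-1/2}$ and $\zeta=w/\eta$. The manifold
$$\{(x,\zeta,\eta)\in p^{-1}(\Delta)\times\C\times\C:\ w(x)=\eta\zeta\}$$
submerses onto the $\eta$-line. The involution $(x,\zeta,\eta)\mapsto(\iota x,-\zeta,\eta)$ fixes $\bigcup\Sigma_j\times\{0\}\times\C$. Blowing up this set and taking the quotient gives a smooth family $M_\eta$. For $\eta\ne0$, $M_\eta$ is a neighborhood of the singular fiber in $X$, while $M_0$ is a crepant resolution of $(S\times\C)/\iota$. The holomorphic volume forms $\Theta/\eta$ extend to one on $M_0$. The bundle $L_1$ extends over the family, and for small $s$ it is ample on $M_0$. This is where the choice of $\beta_1$ is used.

We claim that $L_1|_{M_0}$ has a positively curved weight $\phi_0$ satisfying
$$(\dd\phi_0)^3=(\omega_F|_S+\dd|\zeta|^2)^3$$
off the exceptional divisor, and such that for large $|\zeta|$
\begin{equation}\label{model}
\phi_0=\phi_F|_S+|\zeta|^2+a\log|\zeta|^2+q(\zeta)+u'.
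\end{equation}
Here $a\in\R$, $\nabla^jq=O(|\zeta|^{-2-j})$, and $\Delta q$ and $u'$ decay exponentially with all derivatives. Ricci-flat metrics on such resolutions were constructed by Y. Wang \cite{Wa}; we derive the form that we need.

By a regularized maximum, glue a positively curved weight on $\{|\zeta|<3\}$ to $\phi_F|_S+|\zeta|^2+a\log|\zeta|^2+\mathrm{const}$, with $a$ large. Then add a radial function whose Laplacian has compact support in the product end and keeps the metric positive. This changes $a$, and lets us arrange that the compactly supported difference of the two volume forms has integral zero. The resulting metric has bounded geometry and satisfies Hein's condition SOB(2), since its end is a quotient of a product $S\times\{|\zeta|>R\}$. Under these conditions the Tian-Yau-Hein theorem \cite[Proposition 4.1]{He} solves the Monge-Amp\`ere equation, with a bounded potential $u$ having bounded derivatives and finite Dirichlet energy. In particular all derivatives of $u$ tend to zero at infinity.

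On the end write $u=q+u'$, where $q$ is the average over $S$. Since $(\dd q)^2=0$, the equation has the form
$$\Delta q+\Delta u'=b*\dd u',$$
where the tensor $b$ tends to zero with all derivatives. For compactly supported functions $v$ with zero fiber average, the spectral gap of $S$ gives $\|v\|_{W^{2,2}}\le C\|\Delta v\|_{L^2}$. Subtract the fiber average from the equation, and apply this estimate to $u'$ multiplied by cutoffs and by bounded approximations of $e^{\delta|\zeta|}$. For small $\delta$ the error terms are absorbed. So $u'$, and then $\Delta q$, decay exponentially, with all derivatives by elliptic regularity. Finally $q$ is bounded and even. After subtracting a constant, its expansion at infinity therefore begins at order $|\zeta|^{-2}$. This proves \eqref{model}.

\emph{Step 2. The outer solution.}
Away from the special fibers of $\mathcal X$ consider
$$\phi_{out}=\tau\phi_B+\phi_F+h+c\log\tau+\tau^{-1}v_1.$$
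Here $v_1$ is smooth on $\mathcal X$, and $h$ is a function on $B$ such that $h-a\log|w|^2$ is smooth near each special point, with $a$ from \eqref{model}. Thus $\dd h$ extends to a smooth form $\gamma$ on $B$, and any smooth $\gamma$ with $\int_B\gamma=-2\pi\sum a$ arises in this way. Expanding in $\tau^{-1}$,
$$\mathcal E(\phi_{out})=\frac1\tau\left(\frac{\omega_F^3+3\gamma\wedge\omega_F^2+6\omega_B\wedge\omega_F\wedge\dd v_1}{3\omega_B\wedge\omega_F^2}-c\right)+O(\tau^{-2}).$$
Take $\gamma=c\omega_B-p_*(\omega_F^3)/(3\int_S\omega_F^2)$, with $c$ determined by the integral condition. The bracket then has zero fiber average. We make it vanish by solving a Poisson equation for $v_1$ on each fiber. So $\mathcal E(\phi_{out})=O(\tau^{-2})$.

\emph{Step 3. Gluing.}
Fix a large $R$. Transfer $u'$ to $M_\eta$ by an $\iota$-equivariant smooth trivialization $p^{-1}(\Delta)\cong S\times\Delta$. Outside the sets $\{|\zeta|<R\}$ put
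$$\hat\phi=\phi_{out}+\kappa\cdot(q+u').$$
On $\{R\le|\zeta|\le2R\}$, the weights $\hat\phi-(c-a)\log\tau$ depend smoothly on real $\eta\ge0$, and equal $\phi_0+\mathrm{const}$ at $\eta=0$. Extend them to a smooth family of weights on $\{|\zeta|\le2R\}\subset M_\eta$ with the same property. This defines $\hat\phi$ on $X$.

On $\{|\zeta|\le2R\}$ the metric $\hat\omega$ is a smooth $O(\eta)$ perturbation of the model. The operator $\tau\partial_\tau$, taken at a fixed point of $X$, is one half of the generator of the action $(x,\zeta,\eta)\mapsto(x,\lambda\zeta,\lambda^{-1}\eta)$, $\lambda>0$. This action lifts to the family and to $L_1$. Hence $\partial_\tau\hat\phi=O(\tau^{-1})$ in the frame $\Theta$, with all derivatives. This proves (a) and (b) in this region.

Elsewhere use finitely many holomorphic charts of $\mathcal X$ adapted to $p$, with the base coordinate multiplied by $\tau^{1/2}$. In these charts $\dd\phi_{out}$ is uniformly positive with bounded derivatives. Over $\Delta$ it differs from the product model by $O(\eta|\zeta|)$. Where $\kappa=1$, the form $\dd(q+u')$ is $O(e^{-\delta|\zeta|})$, and it differs from its value in the model by $O(\eta|\zeta|e^{-\delta|\zeta|})$. In the model, adding this form leaves the volume form unchanged. Where $\kappa\ne1$, the form $\dd(\kappa(q+u'))$ is $O(\tau^{-2})$. Finally $\partial_\tau(\kappa(q+u'))=O(\tau^{-1}\varrho^{-2})$. These estimates give (a), and
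$$|\mathcal E(\hat\phi)|\le C\big(\tau^{-1/2}\varrho e^{-\delta'\varrho}+\tau^{-1}\varrho^{-2}+\tau^{-2}\big).$$
This implies (b), because $\varrho\le C\tau^{1/2}$.

\emph{Step 4. The function $\Psi$.}
Let $\Psi_0$ be a radial function of $y=\zeta^2$ with $\partial_y\partial_{\bar y}\Psi_0=(1+|y|^2)^{-5/4}$. With a suitable additive constant, $\Psi_0=a'\log|\zeta|^2+O(|\zeta|^{-1})$ at infinity, and its Laplacian in $\zeta$ is comparable to $|\zeta|^{-3}$. On $M_0$ its Laplacian is nonnegative, and positive off the compact set $\{y=0\}$. Solving a Dirichlet problem and cutting off gives a compactly supported function with positive Laplacian along that set. Add a small multiple of it to $\Psi_0$, so that $\Delta\Psi_0>0$ on all of $M_0$. Extend the added term smoothly over the family, with support in a bounded range of $\zeta$.

Put $\Psi=\kappa\cdot(\Psi_0-a'\log\tau)$ near each singular fiber, and $\Psi=0$ elsewhere. Where $\kappa=1$, (c) follows from the construction. Where $\kappa\ne1$, $\Psi$ is a function on $B$ with bounded derivatives, so $|\dd\Psi|_{\hat\omega}\le C/\tau$. There we also have $|\partial_\tau\Psi|+\varrho^{-3}\le C/\tau$, and (c) follows.
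\end{proof}

\begin{proof}[Proof of Theorem \ref{rate}(1)]
The lower bound follows from \eqref{c2}, applied to any smooth fiber. For the upper bound, write $\tilde\omega=\hat\omega+\dd v$ for $\tau\ge\tau_0$, where
\begin{equation}\label{v}
\partial_\tau v=\log\frac{(\hat\omega+\dd v)^3}{\hat\omega^3}+\mathcal E(\hat\phi).
\end{equation}
Consider
$$v_-=A\tau^{-1/2}\Psi+\tau^{-1/4}-A',\qquad v_+=-v_-.$$
By Lemma \ref{approx}, for large $\tau$ the right side of \eqref{v} evaluated at $v_-$ is at least
$$A\tau^{-1/2}(C^{-1}\varrho^{-3}-C\tau^{-1})-CA^2\tau^{-1}(\varrho^{-6}+\tau^{-2})-C\tau^{-1/2}\varrho^{-3}.$$
Choose $A$ large, and then $\tau_0$ large. This expression is then at least $-C_A\tau^{-3/2}$, whereas
$$\partial_\tau v_-=-\tfrac14\tau^{-5/4}+O(\tau^{-3/2}\log\tau).$$
So $v_-$ is a subsolution for $\tau\ge\tau_0$, and in the same way $v_+$ is a supersolution. Choose $A'$ so that $v_-\le v\le v_+$ at $\tau_0$. The maximum principle gives $|v|\le C$.

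By Lemma \ref{static} (or \cite{ST16}), $\tilde\omega^3/\tau$ is uniformly equivalent to a fixed volume form. Hence $\tilde\omega^3$ and $\hat\omega^3$ are uniformly equivalent, and $\partial_\tau v$ is bounded. As in the proof of Theorem \ref{old} in \cite{Z1}, the parabolic Schwarz lemma and Lemma \ref{approx}(a) give
$$(\partial_\tau-\Delta_{\tilde\omega})(\log tr_{\tilde\omega}\hat\omega-A''v)\le-tr_{\tilde\omega}\hat\omega+C$$
for large $A''$. So $tr_{\tilde\omega}\hat\omega\le C$, and the volume bound yields $C^{-1}\hat\omega\le\tilde\omega\le C\hat\omega$.

A K\"ahler-Ricci flow which is uniformly equivalent to the Euclidean metric on a parabolic cylinder has bounded curvature on a smaller one \cite{ShW}. Apply this in the coordinate balls of Lemma \ref{approx}(a), on the time intervals $[\tau-1,\tau]$. We obtain $|Rm(\tilde\omega)|_{\tilde\omega}\le C$, that is, $Q(t)\le Ce^t$. Theorem \ref{rate} is proved.
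\end{proof}

\end{document}
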